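\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rx}{R_{\max}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\dv}{\,d\mathrm{vol}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{The exact rate of Type-II singularities in Ricci flow on $\RR^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the curvature blow-up rate of complete Ricci flows on $\RR^N$, $N\ge3$, with bounded nonnegative curvature operator and an end asymptotic to a round cylinder. We assume no symmetry and no rate of approach to the cylinder. In dimension three the result covers every finite time singularity of such curvature on $\RR^3$, with no hypothesis on the end. The rate, including its constant, is obtained from the initial metric by solving a one-dimensional heat equation. As applications, we determine which power and logarithmic rates occur, and we show that the maximal scalar curvature of Perelman's standard solution is asymptotic to $(1-t)^{-2}|\log(1-t)|^{-1}$. No solution in the class blows up more slowly.
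\end{abstract}
\maketitle

\section{Introduction}

A solution of the Ricci flow $\p_tg=-2\Ric$ that becomes singular at time $T<\infty$ is of \emph{Type-I} if $(T-t)\sup|\Rm|$ stays bounded, and of \emph{Type-II} otherwise. The known Type-II rates come from special settings. Daskalopoulos and Hamilton \cite{DH} found the rate $(T-t)^{-2}$ on $\RR^2$. In higher dimensions Gu and Zhu \cite{GZ} proved that Type-II singularities exist, and Angenent, Isenberg and Knopf \cite{AIK} constructed rotationally symmetric ones on spheres with the rates $(T-t)^{-2+2/k}$, $k\ge3$.

Our starting point is the theorem of Wu \cite{Wu}. For each $N\ge3$ and $\lambda\ge1$ he constructed rotationally symmetric solutions on $\RR^N$ whose curvature lies between two multiples of $(T-t)^{-(\lambda+1)}$. They are modeled on the Bryant soliton at the origin and on a cylinder at infinity, and their initial data lie between barriers that already have this shape. Di Giovanni \cite{DG} showed that the Bryant soliton appears for every rotationally symmetric, asymptotically cylindrical metric without minimal hyperspheres. This proved a conjecture of Chow and Tian on standard solutions; see also Ding \cite{Ding} for $N=3$. These later results do not give the rate. Analogues of Wu's construction, with rates tied to a prescribed decay at infinity, are known for mean curvature flow \cite{IW,IWZ} and Yamabe flow \cite{CDK}.

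Here we compute the rate from the initial metric. Put $n=N-1\ge2$. Let $\cC_N$ be the set of smooth complete metrics $g_0$ on $\RR^N$ with bounded nonnegative curvature operator that satisfy the following condition.
\begin{itemize}
\item If $N=3$, the Ricci flow from $g_0$ becomes singular in finite time.
\item If $N\ge4$, then $(\RR^N,g_0,p)$ converges smoothly to a round cylinder $\RR\times S^n$ as $p\to\infty$, or $g_0$ is rotationally symmetric with bounded warping function.
\end{itemize}
Let $b$ be the Busemann function of $g_0$, normalized by $\min b=0$. Let $A(x)$ be the area of $\{b=x\}$ for $x>0$, and let $A(x)=0$ for $x\le0$. The function $A$ is nondecreasing, and we will see that its limit is finite and determines the singular time by $A(\infty)=|S^n|(2(n-1)T)^{n/2}$. With $G_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$, define
\begin{equation}\label{eq:V}
V_0=\frac{2T}{n}\Big(1-\frac{A}{A(\infty)}\Big),\qquad V=G_T*V_0 .
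\end{equation}
We write $R$ for the scalar curvature, $\Rx(t)=\sup R(\cdot,t)$, and $f_1\sim f_2$ for $f_1/f_2\to1$.

\begin{thm}\label{main}
Let $N\ge3$ and $g_0\in\cC_N$. The Ricci flow from $g_0$ has the following behavior as $t\nearrow T$.
\begin{enumerate}
\item Let $U=V$, or more generally let $U$ be any $C^1$ function with $U'<0$ and $U\sim V$ at $+\infty$. There is a function $x(t)\to\infty$ such that
\[
U(x(t))\sim T-t\qquad\text{and}\qquad \Rx(t)\sim \frac1{U'(x(t))^{2}} .
\]
\item For every fixed $o\in\RR^N$ we have $R(o,t)\sim\Rx(t)$, and the flows rescaled about $(o,t)$ converge to the Bryant soliton based at its tip. Rescalings about points where $R/\Rx\to0$ converge to the shrinking round cylinder.
\item Let $u$ solve $\p_tu=\Delta_{g(t)}u$ with $u(\cdot,0)=b$. Then, uniformly in $p\in\RR^N$,
\[
\frac{n}{2R(p,t)}=T-t-V(u(p,t))+o(T-t).
\]
\end{enumerate}
\end{thm}

The freedom in the choice of $U$ makes the formula easy to use. For example,
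\begin{equation}\label{eq:power}
V_0(x)\sim Kx^{-m}\quad\Longrightarrow\quad \Rx(t)\sim m^{-2}K^{2/m}(T-t)^{-2-2/m}.
\end{equation}
So Wu's rate with $\lambda=1+2/m$ is shared, with an exact constant, by all metrics in $\cC_N$ that have this area decay. The next result gives the optimal range of rates.

\begin{thm}\label{rates}
Let $N\ge3$. Every flow starting in $\cC_N$ satisfies
\begin{equation}\label{eq:lower}
\liminf_{t\nearrow T}\,(T-t)^2\,|\log(T-t)|\,\Rx(t)\ge T .
\end{equation}
Given $K,T>0$ and $\lambda,\mu\in\RR$, there is a flow starting in $\cC_N$ with singular time $T$ and
\[
\Rx(t)\sim K(T-t)^{-(\lambda+1)}|\log(T-t)|^{\mu}
\]
if and only if $\lambda>1$, or $\lambda=1$ and $\mu>-1$, or $\lambda=1$, $\mu=-1$ and $K\ge T$. Moreover, $\Rx$ can grow faster than any given continuous function on $[0,T)$.
\end{thm}

The class $\cC_N$ contains the standard solutions of Lu and Tian \cite{LT}. Those of Perelman \cite{P2}, which are exactly cylindrical outside a compact set, attain the bound \eqref{eq:lower}.

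\begin{thm}\label{standard}
If $g_0\in\cC_N$ is isometric to a round half-cylinder outside a compact set, then
\[
\Rx(t)\sim\frac{T}{(T-t)^2\,|\log(T-t)|}.
\]
In particular this holds, with $T=1$, for Perelman's standard solution, whatever cap is chosen.
\end{thm}

We use the sign of the curvature throughout. Our results therefore do not apply to metrics of mixed curvature in the classes of \cite{Wu,DG}. For $N\ge4$ we also leave open the case of a non-round cross-section at infinity.

The proof follows the area of the level sets of $u$. The idea of deforming a Busemann function by the heat equation is due to Ni and Tam \cite{NT}, and along Ricci flow to Ni \cite{Ni}. The singularity models come from the classification theorems of Brendle \cite{B20} and Brendle--Naff \cite{BN}. Recovering the curvature at a tip from its speed by the Harnack inequality is an idea from \cite{ADS,ABDS}. The main new step is to show that the area deficit follows the heat equation with \emph{relative} error $o(1)$, however fast or irregularly it decays.

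Section \ref{s:prelim} collects background, and Section \ref{s:formal} explains the formula. Section \ref{s:geom} describes the geometry near time $T$. Section \ref{s:deficit} introduces the area deficit, which is estimated before time $T$ in Section \ref{s:early} and up to time $T$ in Section \ref{s:barriers}. Theorem \ref{main} is proved in Section \ref{s:proof}, and Theorems \ref{rates} and \ref{standard} in Section \ref{s:rates}.

\section{Preliminaries}\label{s:prelim}

We write $M=\RR^N$, $\tau=T-t$ and $\Box=\p_t-\Delta$. Constants $C,c>0$ may depend on $g_0$ and change from line to line. The exponent $\beta\in(0,1)$ depends only on $N$ and may be decreased finitely many times.

\subsection{The flow}
Let $g(t)$, $0\le t<T$, be the maximal complete solution with bounded curvature on compact time intervals \cite{Shi,CZ}. Its curvature operator is nonnegative, so distances decrease. By the Harnack inequality \cite{H93}, $tR(p,t)$ is nondecreasing in $t$. The injectivity radius of $g_0$ is positive \cite{Sh}, so the flow is $\kappa$-noncollapsed at scales at most one on finite time intervals \cite{P1,KL}. We use two further results.

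\begin{itemize}
\item[(P)] \cite[Corollary 11.6]{P1}. For each $w>0$ there are $C$ and $\tau_0$ with the following property. If a complete flow with $\Rm\ge0$ is defined on $[t-\tau_0r^2,t]$ and $\mathrm{vol}\,B_t(p,r)\ge wr^N$, then $R(p,t)\le Cr^{-2}$.
\item[(B)] \cite{B20,BN}. Consider a complete, noncompact, nonflat ancient flow with bounded nonnegative curvature operator that is $\kappa$-noncollapsed at all scales. If $N\ge4$, assume also that it is uniformly PIC, meaning that its isotropic curvatures are at least a fixed positive multiple of $R$. Then it is a shrinking round cylinder $\RR\times S^n$, a quotient of one, or the Bryant soliton.
\end{itemize}

On the Bryant soliton \cite{Bry}, normalized by $R=1$ at the tip, we have $\Ric=\nabla^2f>0$ and $R+|\nabla f|^2=1$. The sphere at distance $s$ from the tip has radius comparable to $\sqrt s$ for large $s$. At infinity $R\to0$ and the rescaled geometry becomes cylindrical. Under the flow the tip is stationary and $\p_tR=2\Ric(\nabla f,\nabla f)$.

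\begin{lemma}\label{pic}
If $N\ge4$, then $T<\infty$ and the flow is uniformly PIC on $[T/2,T)$.
\end{lemma}
\begin{proof}
The limits of the flow at spatial infinity are shrinking round cylinders, by uniqueness or by symmetry. Hence $T<\infty$. For small $t>0$ the image of $\Rm$ is a parallel subalgebra of $\mathfrak{so}(n+1)$ by \cite{H86}. The limits at infinity show that it contains a copy of the maximal subalgebra $\mathfrak{so}(n)$. If it were equal to $\mathfrak{so}(n)$, then $M$ would split off a line and be isometric to its limit $\RR\times S^n$. So $\Rm>0$. Since the cylinder has positive isotropic curvature, the curvature tensors at this time lie in a compact subset of the interior of the PIC cone. The claim now follows from the pinching estimates of \cite{H97} for $N=4$ and \cite[Theorem 2.1]{B19} for $N\ge5$. Both are given by convex sets invariant under Hamilton's ODE, so they apply to complete flows with bounded curvature.
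\end{proof}

\subsection{Busemann functions}
Consider a complete manifold with nonnegative sectional curvature and one end. Its Busemann function is the supremum of the Busemann functions of all rays from a base point, normalized to have minimum zero. We recall some facts from \cite{CG,Sh}. This function is convex, proper and $1$-Lipschitz. From every point there is a ray along which it increases at unit speed; we call this an \emph{ascending ray}. Its direction is a subgradient. The positive level sets are connected convex hypersurfaces, and their area is a continuous nondecreasing function of the level. On $\RR^N$ the corresponding sublevel sets are topological balls.

We write $b_t$ and $A_t$ for the Busemann and area functions of $g(t)$, so $b=b_0$ and $A=A_0$. Since $|\nabla b|=1$ almost everywhere, the nonnegative measure $\Delta b$ gives mass $A(\infty)-A(x)$ to $\{b>x\}$ for $x>0$.

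The function $A$ is not constant on $(0,\infty)$. Otherwise $\nabla^2b=0$ on the dense set $\{b>0\}$. Through every point, and in particular through the soul, there would then pass a complete geodesic contained in a level set of $b$. The concave functions used to construct the soul are constant on such a geodesic. It would therefore lie in the soul, which is a point. Consequently
\[
x_e:=\sup\{x:A(x)<A(\infty)\}\in(0,\infty].
\]
Lemma \ref{end} will show that $A(\infty)<\infty$. By the continuity of $A$, the finite measure $\mathfrak m=-dV_0$ is concentrated on $[0,x_e)$.

\subsection{The function $V$}
Let $\Phi$ be the standard normal distribution function. Then
\begin{equation}\label{eq:Vm}
V(x)=\int\Phi\Big(\frac{y-x}{\sqrt{2T}}\Big)d\mathfrak m(y)\ge V_0(x')\,\Phi\Big(\frac{x'-x}{\sqrt{2T}}\Big)\qquad\text{for }0<x'<x_e .
\end{equation}
Thus $0<V\le T$ and $V'<0$. With $\ell=\log(3T/V)\ge1$ we have
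\begin{equation}\label{eq:grad}
T\,(V'/V)^2\le\log(T/V),\qquad \ell'^2+|\ell''|\le C\ell .
\end{equation}
The first inequality is Hamilton's gradient estimate \cite{H93b}. It follows from Jensen's inequality $T\ge V(x+z)\ge V(x)\exp(zV'(x)/V(x)-z^2/4T)$ by optimizing in $z$. The second follows by splitting the integral for $V''$ at distance $C\sqrt\ell$ from $x$. In particular, as $\tau\to0$,
\begin{equation}\label{eq:shift}
V(y)\sim V(x)\quad\text{if $V(x)$ is comparable to $\tau$ and }|y-x|=O(\sqrt\tau).
\end{equation}

\subsection{The heat flow of $b$}
Let $u$ be the solution of linear growth of $\Box u=0$ with $u(\cdot,0)=b$. It is convex at each time \cite[Theorem 2.2]{Ni}. Put
\[
h=\nabla^2u,\qquad H=\Delta u=\p_tu,\qquad q=1-|\nabla u|^2 .
\]
Then $|h|\le H$, $\Box q=2|h|^2$, $\Box H=2\langle\Ric,h\rangle$ and $0\le q\le1$. Fix $t_1<T$. On $(0,t_1]$ we have $\Box(t|h|^2-Cq)\le0$. The maximum principle and interior estimates give, with constants depending on $t_1$,
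\begin{equation}\label{eq:short}
tH^2\le Cq,\qquad b\le u\le b+C\sqrt t,\qquad |\nabla^k\Rm|+\sqrt t\,|\nabla^kh|\le C_kt^{-k/2}.
\end{equation}

\section{The formal solution}\label{s:formal}

This section is motivation and is not used in the proofs. For a metric $ds^2+\psi^2g_{S^n}$, the flow gives
\[
\p_t\psi^2=(\psi^2)_{ss}-2(n-1)+2(n-2)\psi_s^2 .
\]
Write $\psi^2=2(n-1)(\tau-y)$. Up to quadratic terms, $y$ solves the heat equation with initial value $V_0$, where position is measured from spatial infinity. Near time $T$ we therefore expect $\psi^2\approx2(n-1)(\tau-V(x))$. The tip is then located where $V(x)=\tau$, and it moves with speed $1/|V'(x)|$. The tip of a Bryant soliton moves with speed $\sqrt{\Rx}$ relative to its end. Equating the two speeds gives Theorem \ref{main}(1).

\section{Geometry near the singular time}\label{s:geom}

The arguments of this section are adaptations of Perelman's \cite{P1,P2}. Let $r(p,t)$ be the largest $r\le1$ such that $R\le r^{-2}$ on $B_t(p,r)$.

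\begin{lemma}\label{model}
Suppose that $t_i\to T$ and $r_i=r(p_i,t_i)\to0$, and rescale the flow by $r_i^{-2}$ about $(p_i,t_i)$. A subsequence converges smoothly, on bounded backward time intervals, to the shrinking round cylinder or to the Bryant soliton. The rescaled functions $b_{t_i}-b_{t_i}(p_i)$ converge to an arclength coordinate on the axis in the first case. In the second case they converge to a proper function that is bounded below.
\end{lemma}
We call the limit the \emph{model} of the sequence.
\begin{proof}
After rescaling, noncollapsing bounds the volume of $B(p_i,1)$ from below. By (P) the curvature is bounded at bounded distance, and the Harnack inequality extends these bounds backward in time. We obtain a complete, noncompact, nonflat, noncollapsed ancient limit with $\Rm\ge0$ and $\p_tR\ge0$. It is uniformly PIC if $N\ge4$.

Suppose its final slice has unbounded curvature. It is then not the product of a line and a compact manifold, so it has one end. Point selection and Toponogov's theorem give points $y_j\to\infty$, with $R(y_j)\to\infty$, about which rescalings converge to an ancient solution with bounded curvature that splits off a line. By (B) this is $\RR\times S^n/\Gamma$. The level sets through $y_j$ of the Busemann function of the slice then have area tending to zero, contrary to the monotonicity of area. So the curvature is bounded and (B) applies.

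Any limit of the rescaled Busemann functions is convex and has ascending rays. On the Bryant soliton, rays from the tip are radial, so the limit equals $s+O(1+\sqrt s)$. On a quotient of the cylinder, lift the limit to $\RR\times S^n$. It is constant on the spheres, so it equals $\pm s$ or $|s-s_0|$ up to a constant. In the latter case a sublevel set of $b_{t_i}$ would be an interval bundle over a space form, and not a ball. In the former case the quotient is $\RR\times S^n/\Gamma$ and a level set of $b_{t_i}$ is homeomorphic to $S^n/\Gamma$. Hence $\Gamma$ is trivial.
\end{proof}

It follows that $R$ is comparable to $r^{-2}$ where $r$ is small, and that $|\p_tR|\le C(1+R)^2$ for $t\ge T/2$. Set
\[
\cA(t)=|S^n|\,(2(n-1)\tau)^{n/2}.
\]

\begin{lemma}\label{end}
We have $A_t(\infty)=\cA(t)$ for $0\le t<T$. If $p_i\to\infty$, then a subsequence of the flows based at $p_i$ converges on $(0,T)$ to $\RR\times Y(t)$. Here $Y(t)$ is a sphere of area $\cA(t)$, which is round if $N\ge4$. The functions $u-b(p_i)$ converge to the coordinate on $\RR$.
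\end{lemma}
\begin{proof}
We first claim that $\limsup_{p\to\infty}R(p,t)\to\infty$ as $t\to T$. If not, the bound on $\p_tR$ shows that $R$ is bounded up to time $T$ outside some compact set. Distances decrease, so noncollapsing and volume comparison bound from below the volume ratios of small balls centered in that set. Then (P) bounds the curvature there too, which is impossible.

For $N\ge4$ the limits are shrinking round cylinders, and the claim shows that they become extinct exactly at time $T$.

Let $N=3$. For $t$ near $T$, the claim gives points of large curvature arbitrarily far out. Their models are cylinders, since a Bryant model contains the minimum set of $b_t$. So $A_t(\infty)$ is finite and tends to zero as $t\to T$. In particular the volume growth is linear, and this holds at all times because the metrics are bi-Lipschitz equivalent. (Compare \cite{CRW}.) Every limit at infinity splits off a line, and the other factor $Y$ is compact because the volume growth is linear. By Gauss--Bonnet the area of $Y(t)$ decreases at the rate $8\pi$ once we know that $Y$ is a sphere.

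In all dimensions $b_t-b_t(p_i)$ converges to the coordinate on $\RR$, as in Lemma \ref{model}. Hence $Y(t)$ is a sphere of area $A_t(\infty)$, and the formula for $A_t(\infty)$ follows. The limit of $u-b(p_i)$ is a Lipschitz solution of the heat equation that starts from this coordinate, so it equals the coordinate.
\end{proof}

\begin{prop}\label{structure}
The following hold as $t\to T$.
\begin{enumerate}
\item[(a)] Uniformly in $p$, we have $\dfrac n{2\tau R(p,t)}=\Big(\dfrac{A_t(b_t(p))}{\cA(t)}\Big)^{2/n}+o(1)$.
\item[(b)] We have $\tau\Rx\to\infty$, the value $\Rx(t)$ is attained at some point $o_t$, and $\Rx'=o(\Rx^2)$ almost everywhere.
\item[(c)] If $R(p_i,t_i)/\Rx(t_i)\to0$, the model is the cylinder. If this ratio is bounded below, the model is the Bryant soliton, $o_{t_i}$ converges to its tip, and $b_{t_i}(p_i)=O(\Rx^{-1/2})$.
\end{enumerate}
\end{prop}
\begin{proof}
The coarea formula gives $\mathrm{vol}\,B_t(p,r)\le2r\cA(t)$. By noncollapsing $r(p,t)\le C\sqrt\tau$, so Lemma \ref{model} applies to every sequence with $t_i\to T$.

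If the model is the cylinder, the level set of $b_t$ through $p$ has area asymptotic to $|S^n|(n(n-1)/R)^{n/2}$. If the model is the Bryant soliton, the level sets of the limit function have unbounded area. Then $\tau R\to\infty$, and both sides of (a) tend to zero. This proves (a).

Let $m_t$ be a minimum point of $b_t$. Its model must be the Bryant soliton. Every Bryant model contains $m_t$ at bounded distance, so it is this same model. A point $p$ with cylindrical model must satisfy $b_t(p)R(m_t)^{1/2}\to\infty$. Its level set then has area much larger than $R(m_t)^{-n/2}$, so $R(p)/R(m_t)\to0$. This proves (c) and the first two assertions of (b). The last one holds because $\p_tR=0$ at the tip of the soliton.
\end{proof}

By interior estimates and $|\nabla u|\le1$, for $t$ near $T$ we have
\begin{equation}\label{eq:long}
|\nabla^k\Rm|\le C_kR^{1+k/2},\qquad|\nabla^kh|\le C_kR^{(k+1)/2}.
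\end{equation}

\begin{lemma}\label{speed}
For each $\delta>0$ there is $\eta>0$ with the following property. Suppose that $t'<t''$ are close enough to $T$ and that $R(p,t)\le\eta\Rx(t)$ on $[t',t'']$. Then $|\p_t(n/2R(p,t))+1|\le\delta$ on $[t',t'']$, and $D(t)=d_t(p,o_t)$ satisfies
\[
\Big|D(t')-D(t'')-\int_{t'}^{t''}\sqrt{\Rx}\,dt\Big|\le\delta\int_{t'}^{t''}\sqrt{\Rx}\,dt+\Rx(t')^{-1/2}.
\]
\end{lemma}
\begin{proof}
The first assertion follows from the convergence to the cylinder. For the second, divide $[t',t'']$ into intervals $[s,s+1/\Rx(s)]$ and one shorter interval. On each of them $\Rx$ changes by a factor $1+o(1)$, and $o_t$ moves by $o(\Rx^{-1/2})$, by Proposition \ref{structure}.

The distance from $o_s$ to $p$ decreases at the rate $\int\Ric(\gamma',\gamma')$, taken along a minimizing geodesic $\gamma$. Fix a large $L$ and take $\eta$ small. The initial segment of length $L\Rx^{-1/2}$ contributes $(|\nabla f|(L)+o(1))\sqrt{\Rx}$, and $|\nabla f|(L)\to1$ as $L\to\infty$. On the rest of $\gamma$ we have $R\le\omega_L\Rx$, where $\omega_L\to0$. By the second variation estimate \cite[Lemma 8.3(b)]{P1}, this part contributes between $0$ and $C\sqrt{\omega_L\Rx}$. Now sum over the intervals.
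\end{proof}

\section{The area deficit}\label{s:deficit}

Let $\theta(t)=2\tau/(n\cA(t))$, so that $\theta'/\theta=(n-2)/2\tau$. Let $d\nu=\theta H\dv$. By Lemma \ref{end}, $\nu$ has total mass $2\tau/n$. Define
\begin{equation}\label{eq:vj}
v(x,t)=\nu\{u>x\}=\frac{2\tau}n-\theta\int_{\{u=x\}}|\nabla u|,\qquad j(x,t)=\theta\int_{\{u=x\}}q\,|\nabla u| .
\end{equation}
Both take values in $[0,\tau]$, and $v$ is nonincreasing in $x$. As $t\to0$ we have $|\nabla u|\to1$ almost everywhere, by convexity. Hence $q\to0$ almost everywhere, and an integration by parts shows that $u_*\nu\to\mathfrak m$ weakly. Put
\[
E=2\Ric-\Big(R-\frac{n-2}{2\tau}\Big)g+\frac{2R}n\,du\otimes du,\qquad F=q\,|\nabla u|^2,\qquad h_{uu}=h(\nabla u,\nabla u).
\]
The tensor $E$ vanishes on the limits in Lemma \ref{end}; for $n=2$ this does not require roundness. So $q$, $h$, $E$ and their derivatives tend to zero at spatial infinity.

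\begin{lemma}
Let $\varphi(x,t)$ and $\chi(x,t)$ be smooth and bounded with their derivatives, and let $\chi$ decay rapidly as $x\to\infty$. Evaluate both at $x=u$. For $t>0$,
\begin{gather}
\frac d{dt}\int\varphi\,d\nu=\int\big(\varphi_t+(1-q)\varphi_{xx}+2H\varphi_x\big)d\nu+\theta\int\varphi\Big(\langle E,h\rangle-\frac{2R}nh_{uu}\Big)\dv,\label{eq:W1}\\
\frac d{dt}\,\theta\!\int\chi F\dv=\theta\int\Big((\chi_t+\chi_{xx})F+\chi\,\Box F+\chi\Big(\frac{n-2}{2\tau}-R\Big)F+\chi_xP\Big)\dv,\label{eq:W2}\\
2\theta\int\varphi\,h_{uu}\dv=\theta\int\varphi_xF\dv+\int\varphi\,q\,d\nu,\label{eq:W3}
\end{gather}
where $P=2FH+q^2H-4qh_{uu}$. Moreover $|P|\le7qH$ and $|\Box F|\le10H^2$.
\end{lemma}
\begin{proof}
We use the identities
\[
\frac d{dt}\int f_1f_2\dv=\int\big(f_1\Box f_2+f_2(\p_t+\Delta-R)f_1\big)\dv,\qquad(\p_t+\Delta)\varphi=\varphi_t+(1-q)\varphi_{xx}+2H\varphi_x .
\]
Taking $f_2=H$ gives \eqref{eq:W1}. Taking $f_2=F$ gives \eqref{eq:W2}, after the integration by parts
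\[
-\int\chi_{xx}qF\dv=\int\chi_x\dive(q^2\nabla u)\dv .
\]
Integrating $\dive(\varphi q\nabla u)$ gives \eqref{eq:W3}. The bounds follow from $\nabla q=-2h(\nabla u)$ and $\Box F=2(1-2q)|h|^2+2|\nabla q|^2$. The integrations are justified by cutting off in $u$, since $H$ is integrable and the volume growth is linear.
\end{proof}

The next lemma says that a small deficit forces the geometry beyond that level to be nearly cylindrical.

\begin{lemma}\label{slice}
Fix a time and $0<\rho\le\sqrt\tau$. Suppose that on $\Omega=\{u\ge x\}$ we have $|\nabla u|\ge c_0$, the injectivity radius is at least $c_0\rho$, and $\rho^{k+2}|\nabla^k\Rm|+\rho^{k+1}|\nabla^kh|\le C_0$ for $k\le2$. Then on $\Omega$
\[
q+\rho H+\rho^2|E|\le C(c_0,C_0)\Big(\rho^{-n}\int_\Omega H\dv\Big)^{\beta}.
\]
\end{lemma}
\begin{proof}
Scale so that $\rho=1$, and let $m=\int_\Omega H\dv$. We may assume that $m$ is small. It suffices to estimate at a point $p$ with $u(p)=x$. Let $\zeta$ be a nondecreasing $C^2$ function with $\zeta(s)=s_+^3$ for $s\le1$ that is constant for $s\ge2$. Then
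\[
\int\zeta'(u-x)|\nabla u|^2(q+|E|^2)\dv=-\int\zeta(u-x)\dive\big((q+|E|^2)\nabla u\big)\dv .
\]
Since $\mathcal L_{\nabla u}g=2h$, the tensor $\nabla_{\nabla u}\Ric$ is a linear combination of contractions of $\nabla^2h$ and $\Rm\otimes h$. So the divergence on the right is $O(H)$, apart from terms linear in $\nabla^2h$. Integrating those by parts twice bounds the right side by $Cm$.

For small $r$, consider the ball of radius $cr$ centered at distance $r$ from $p$ in the direction of $\nabla u$. By convexity it lies in $\{x+cr<u<x+1\}$, and the segments joining it to $p$ lie in $\Omega$. It contains a point where $q+|E|^2+H\le Cmr^{-N-2}$. This function is Lipschitz, so its value at $p$ is at most $C(r+mr^{-N-2})$. Take $r=m^{1/(N+3)}$.
\end{proof}

\section{The deficit before the singular time}\label{s:early}

Fix $t_1\in(0,T)$ and $x'\in(0,x_e)$. In this section constants may depend on $t_1$ and $x'$. Our goal is the following statement.

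\begin{prop}\label{early}
As $x_0\to\infty$,
\[
\big(G_{T-t_1}*v(\cdot,t_1)\big)(x_0)\sim V(x_0),\qquad\big(G_{T-t_1}*j(\cdot,t_1)\big)(x_0)=o(V(x_0)).
\]
\end{prop}

The function $b$ may have corners arbitrarily far out. We first show that they are mild where the deficit is small.

\begin{lemma}\label{corner}
If $0<t\le t_1$ and $b(p)\ge x'/4$, then $q(p,t)\le C\big(t+V_0(b(p))\big)^\beta$.
\end{lemma}
\begin{proof}
We work in the metric $g_0$. Let $m$ be the $\Delta b$-measure of $\{b>b(p)\}$, which is a constant multiple of $V_0(b(p))$. Put $r=t^{1/4}$ and $s=(r+m)^{1/(n+2)}$. We may assume that $s$ is small. Let $\gamma$ be an ascending ray from $p$, extended backward to $p'=\gamma(-r)$. Identify the tangent spaces along $\gamma$ by parallel transport. Let $\xi=\gamma'$, let $\xi'$ be the direction of an ascending ray from $p'$, and let $\varrho=|\xi'-\xi|$.

For $|z|\le s$ define
\[
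k(z)=b(\exp_{\gamma(s)}z)-b(\gamma(s))-\langle\xi,z\rangle .
\]
This function is nonnegative, Lipschitz and convex on radial lines, and $k(0)=0$. The ball $B(\gamma(s),s)$ lies in $\{b>b(p)\}$. For almost every $\sigma\le s$, the divergence theorem therefore gives
\[
\int_{S^n}k(\sigma e)\,de\le\sigma\int_{S^n}\p_\sigma k(\sigma e)\,de\le\sigma\,(m\sigma^{-n}+C\sigma^2).
\]
Hence $\int_{|z|\le s}k\le Cs^{n+4}$. As $k$ is Lipschitz, $k\le Cs^{1+2/(n+2)}$.

On the other hand, $b(\exp_{p'}y)\ge b(p')+\langle\xi',y\rangle$ and $b(p')\ge b(p)-r$. For a unit vector $e$, the points $\exp_{p'}((s+r)\xi+se)$ and $\exp_{\gamma(s)}(se)$ are within $Cs^3$ of each other. Choosing $e$ in the direction of $\xi'-\xi$, we get
\[
k(se)\ge s(\varrho-\varrho^2/2)-2r-Cs^3 .
\]
Thus $\varrho(2-\varrho)\le Cs^{2/(n+2)}$.

Averaging the subgradient inequalities at $p$ and $p'$ gives $b\ge b(p)-\frac s2|\xi+\xi'|-r-Cs^3$ on $B(p,s)$. But $b$ decreases at a definite rate along a segment from $p$ to its minimum set, because $b(p)\ge x'/4$. So $|\xi+\xi'|\ge c$, which bounds $\varrho$ away from $2$. We conclude that $\varrho\le Cs^{2/(n+2)}$.

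Finally, $b(p)-b(p')\ge r\langle\xi',\xi\rangle$. By \eqref{eq:short} and the convexity of $u$,
\[
|\nabla u(p,t)|\ge\frac{u(p,t)-u(p',t)}r\ge1-\frac{\varrho^2}2-Cr.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{early}]
Define
\[
\Psi(x,t)=\frac1{V(x_0)}\Phi\Big(\frac{x-x_0}{\sqrt{2\tau}}\Big),\qquad I(t)=\int\Psi\,d\nu=\int\Psi_xv\,dx,\qquad J(t)=\int\Psi_xj\,dx .
\]
Then $\Psi_t+\Psi_{xx}=0$, $I(0^+)=1$ and $J(0^+)=0$. We must show that $I(t_1)\to1$ and $J(t_1)\to0$. Let $a=\Psi_x/\Psi>0$ and $a_0=a(\cdot,0)$. On $[0,t_1]$ the derivatives $a_x$ and $a_{xx}$ are bounded, and $1+a$ is comparable to $1+a_0$. No constant below depends on $x_0$.

\emph{Step 1: there is $\gamma\in(0,1)$ such that, if $x_0$ is large and $I(t)\le2$, then}
\begin{equation}\label{eq:small}
q+\sqrt t\,(H+|E|)\le C\Psi(u,t)^{-\gamma}.
\end{equation}
By \eqref{eq:short} this is clear where $\Psi\le1$. For large $x_0$, \eqref{eq:Vm} gives $V(x_0)\ge\Phi((x'/2-x_0)/\sqrt{2T})$. Hence $\Psi(u,t)\ge1$ implies
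\[
u\ge \frac{x'}2+\frac t{2T}\Big(x_0-\frac{x'}2\Big).
\]
For large $x_0$, it follows from \eqref{eq:short} that $b\ge x'/4$ and $u-\min u\ge x'/4$ at such points. By convexity $|\nabla u|\ge c$ there.

Since $v(u,t)\le I/\Psi$, Lemma \ref{slice} with $\rho=c\sqrt t$ yields
\[
q+t|E|\le Ct^{-n\beta/2}\Psi^{-\beta}.
\]
Interpolating with $|E|\le C$ gives the bound for $E$.

Next, $G_t*V_0$ is decreasing and $\int\Psi_x\,(G_t*V_0)\,dx=1$. Using $u\le b+C\sqrt t$, we get
\[
V_0(b)\le C\,(G_t*V_0)(u)\le C/\Psi .
\]
Lemma \ref{corner} now gives
\[
q\le C\Psi^{-\beta}+C\min\{t^\beta,\,t^{-n\beta/2}\Psi^{-\beta}\}\le C\Psi^{-2\gamma}
\]
for small $\gamma$. The bound for $H$ follows from $tH^2\le Cq$.

\emph{Step 2: the total error is small.} Let
\[
\mathcal E(t)=\int\big(a^2+(1+a)t^{-1/2}\big)\Psi^{1-\gamma}d\nu,\qquad\delta=\int\Psi(x,0)^{1-\gamma}d\mathfrak m(x).
\]
We claim that $\int_0^{t_1}\mathcal E\,dt\le C\delta$ and that $\delta\to0$.

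Apply \eqref{eq:W1} to $\varphi=w\Psi^{1-\gamma}$, where $w=\exp(\Lambda e^{-a_0\sqrt t}-\Lambda'\sqrt t)$. We have
\[
\big(\p_t+(1-q)\p_x^2\big)\Psi^{1-\gamma}\le\big(-\gamma(1-\gamma)a^2+C\big)\Psi^{1-\gamma}.
\]
Also $H\le Ct^{-1/2}$, $|E|\le C$, $h_{uu}\ge0$ and $(1+a)|w_x|+|w_{xx}|\le C(\Lambda)w$. With $s=a_0\sqrt t$, it follows that
\[
\frac d{dt}\int\varphi\,d\nu\le\int t^{-1/2}\Big[a_0\Big(C-cs-\frac\Lambda2e^{-s}\Big)+C(\Lambda)-\frac{\Lambda'}2\Big]\varphi\,d\nu .
\]
Choose $\Lambda$ so large that the factor multiplying $a_0$ is at most $-c(1+s)/2$, and then choose $\Lambda'$ large. The right side is then at most $-c\,\mathcal E$. As $w$ is bounded above and below, integration gives the first claim.

By \eqref{eq:Vm}, applied at a point between $x$ and $x_e$, we have $\Psi(x,0)\to0$ for each $x<x_e$. This is $\mathfrak m$-almost every $x$. Since $\int\Psi(x,0)\,d\mathfrak m=1$, the functions $\Psi^{1-\gamma}$ are uniformly integrable. So $\delta\to0$.

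\emph{Step 3: conclusion.} As long as $I\le2$, we obtain from \eqref{eq:W1}, \eqref{eq:W3} and \eqref{eq:small} that
\[
-C\mathcal E-CJ\le I'\le C\mathcal E .
\]
Thus $I\le1+C\delta<2$ on all of $(0,t_1]$ when $x_0$ is large. From \eqref{eq:W2} with $\chi=\Psi_x$, and from \eqref{eq:small}, we get $J'\le CJ+C\mathcal E$. Hence $J\le C\delta$, and then $|I-1|\le C\delta$.
\end{proof}

\section{Upper and lower barriers}\label{s:barriers}

We now carry Proposition \ref{early} up to the singular time. Write $\alpha=(n/2\tau R)^{n/2}$.

\begin{lemma}\label{good}
If $t$ is close enough to $T$ and $v(x,t)\le\tau/2n$, then $|\nabla u|\ge\frac12$ and $\frac{n-1}2\le\tau R\le n$ on $\{u\ge x\}$. The set $\{u=x\}$ has diameter at most $C\sqrt\tau$. At each of its points, as $t\to T$,
\begin{equation}\label{eq:limit}
\frac v\tau=\frac2n\big(1-\alpha|\nabla u|\big)+o(1),\qquad\frac j\tau=\frac2n\,\alpha\,q\,|\nabla u|+o(1).
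\end{equation}
\end{lemma}
\begin{proof}
Consider points with $|\nabla u|\ge\frac12$ and $\tau R\le n$ at times tending to $T$. Their model is the cylinder. The rescaled functions $u$ converge to a convex ancient solution of the heat equation with bounded gradient. By convexity it is constant on the spheres, and by Liouville's theorem on $\RR$ it is linear. The level sets of $u$ are connected, so the level set through the base point converges to a cross-section. This proves \eqref{eq:limit} and the diameter bound at such points.

By Proposition \ref{structure}(a), $\alpha\le1+o(1)$ everywhere, which gives the lower bound for $\tau R$. Near spatial infinity $|\nabla u|$ and $\alpha$ are close to $1$. If the remaining bounds fail, there is therefore a highest level $x_*\ge x$ containing a point with $|\nabla u|\le\frac12$ or $\tau R\ge n$. By continuity the previous paragraph applies at that point, where $\alpha|\nabla u|\le\frac12+o(1)$. So $v(x_*,t)>\tau/2n$, contrary to the monotonicity of $v$.
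\end{proof}

\begin{lemma}\label{pde}
If $t$ is close enough to $T$, then wherever $v<\tau/2n$ we have
\[
-C\frac j\tau-C\Big(\frac v\tau\Big)^{1+\beta}\le v_t-v_{xx}\le C\Big(\frac v\tau\Big)^{1+\beta},\qquad j_t-j_{xx}\le-\frac j{2\tau}+C\Big(\frac v\tau\Big)^{1+\beta}.
\]
\end{lemma}
\begin{proof}
Scale so that $\tau=1$, and put $S[f](x)=\theta\int_{\{u>x\}}f\dv$. By the coarea formula, \eqref{eq:W1} and \eqref{eq:W2} are the weak forms of
\begin{align*}
v_t-v_{xx}&=-S[qH]_{xx}-2S[H^2]_x+S[\langle E,h\rangle]-\tfrac2nS[Rh_{uu}],\\
j_t-j_{xx}&=S[P]_{xx}-S[\Box F]_x+\theta\int_{\{u=x\}}\Big(\frac{n-2}2-R\Big)q\,|\nabla u| .
\end{align*}
Let $f$ be one of $qH$, $H^2$, $\langle E,h\rangle$, $P$ and $\Box F$. By Lemmas \ref{good} and \ref{slice} and by \eqref{eq:long}, we have $|f|\le Cv(x)^\beta H$ on $\{u\ge x\}$. Hence $|S[f]|\le Cv(x)^{1+\beta}$ on $[x,\infty)$. All $x$-derivatives of $S[f]$ are bounded there, again by \eqref{eq:long} and Lemma \ref{good}. Interpolation on $[x,\infty)$ bounds the first two of them by $Cv(x)^{1+\beta/2}$.

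Finally, $0\le2S[h_{uu}]=j+S[qH]$ by \eqref{eq:W3}, and $\frac{n-1}2\le R\le n$. The lemma follows after halving $\beta$.
\end{proof}

\begin{prop}\label{late}
There are $C$ and $\eps_0>0$ with the following property. Let $\eps$ range over a compact subset of $(0,\eps_0]$. If $t$ is close enough to $T$ and $V(x)=\eps\tau$, then $v(x,t)<\tau/2n$, and on $\{u=x\}$
\[
\Big|\frac n{2\tau R}-1+\eps\Big|+q\le C\eps^{1+\beta}.
\]
\end{prop}
\begin{proof}
\emph{Step 1: truncation.} Let $\Gamma$ be a smooth nondecreasing function with $\Gamma(s)=s$ for $s\le1/8n$ that is constant for $s\ge1/4n$, and with $\Gamma(s)\le s$. Put
\[
v^+=\tau\,\Gamma(v/\tau),\qquad v^-=v^+-\Lambda\,\Gamma'(v/\tau)\,j .
\]
Where $v\ge\tau/8n$, the quantities $v^\pm_t$ and $v^\pm_{xx}$ are bounded, by \eqref{eq:long} and Lemma \ref{good}. So for a large fixed $\Lambda$, Lemma \ref{pde} gives, on all of $\RR$ and for $t$ near $T$,
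\begin{equation}\label{eq:pm}
\pm(\p_t-\p_x^2)v^\pm\le C(v^+/\tau)^{1+\beta}.
\end{equation}

Let $W^\pm$ be the bounded solutions of the heat equation that agree with $v^\pm$ at a time $t_1$, to be chosen below. At that time the truncation changes $v$ and $j$ only on a half-line $x\le x_1$. By \eqref{eq:Vm}, the effect of this change at time $T$ is $o(V(x))$. Proposition \ref{early} therefore gives
\begin{equation}\label{eq:W}
W^\pm(x,T)\sim V(x)\qquad\text{as }x\to\infty .
\end{equation}
As $W^+$ is nonincreasing in $x$, we also have $0\le W^+(x,t)\le2W^+(x,T)\le C_0V(x)$ for all $x$, where $C_0$ depends on $t_1$. The function $y=v^+-W^+$ satisfies
\begin{equation}\label{eq:y}
y_t-y_{xx}\le C_1\min\{1,C_0V/\tau\}^{1+\beta}+C_1\min\{1,y_+/\tau\}^{1+\beta},
\end{equation}
where $C_1\ge1$ does not depend on $t_1$.

\emph{Step 2: the barriers.} Let $k=1+\beta/2$ and $m=4C_1+1$. Choose $\delta\in(0,1)$ with $16C_1\delta^\beta\le\beta$. Set
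\[
z=K\tau^{-1}e^{-(1+L\tau)\ell(x)},\qquad Z=\tau(\delta z^k+z^m).
\]
By \eqref{eq:grad}, for $1\le i\le m$ and $L\tau\le1$ we have
\[
(\p_t-\p_x^2)(\tau z^i)\ge z^i\big(i-1+i\tau\ell\,(L-Ci)\big).
\]
Choose $L=Cm$, and then choose $t_1$ so that $L(T-t_1)\le\beta/3$. Then
\[
(\p_t-\p_x^2)Z\ge\tfrac\beta2\delta z^k+(m-1)z^m .
\]
Treating the cases $z\le1$ and $z\ge1$ separately, we find
\[
C_1\min\{1,Z/\tau\}^{1+\beta}\le\tfrac\beta4\delta z^k+(m-1)z^m .
\]
Since $k(1+L\tau)\le1+\beta$ and $\tau^{-L\tau}$ is bounded, for large $K$ we also have
\[
C_1\min\{1,C_0V/\tau\}^{1+\beta}\le C_1(C_0V/\tau)^{k(1+L\tau)}\le\tfrac\beta4\delta z^k .
\]
Thus $Z$ is a supersolution of \eqref{eq:y}. The comparison principle for bounded solutions gives $v^+\le W^++Z$ on $\RR\times[t_1,T)$.

Since $z\le CV/\tau$ and $v^+\le\tau$, this implies $v^+\le CV$ everywhere. The right side of \eqref{eq:pm} is then at most $Cz^k$. A second comparison gives $v^-\ge W^--C\tau z^k$.

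\emph{Step 3: conclusion.} Let $V(x)=\eps\tau$ with $\eps\le\eps_0$ small. As $t\to T$ we have $x\to\infty$, and $W^\pm_{xx}$ tends to zero at infinity uniformly for times near $T$. So \eqref{eq:W} gives
\[
W^\pm(x,t)=W^\pm(x,T)+o(\tau)=\eps\tau+o(\tau).
\]
Also $z\le C\eps$. Hence $v^+<\tau/8n$, so that $v^+=v$ and $v^-=v-\Lambda j$. The two barriers now give $|v/\tau-\eps|+j/\tau\le C\eps^k$. By \eqref{eq:limit}, $q=O(\eps^k)$ and $\alpha=1-\frac n2\eps+O(\eps^k)$. The proposition follows after halving $\beta$.
\end{proof}

\section{Asymptotics of the solution}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\delta>0$, and then $\eps>0$ with $\eps^\beta\ll\delta^2$. Take $\eta$ from Lemma \ref{speed} for the tolerance $\eps^2$. In this proof $\tau\to0$ is a parameter, and we set $\tau_*=\tau/\eps$ and $t_*=T-\tau_*$. The constants in $O(\cdot)$ do not depend on $\delta$ or $\eps$.

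For $\delta\le\lambda\le2$, define $x_\lambda$ by $U(x_\lambda)=\lambda\tau$, and let $S_\lambda=\{u(\cdot,t_*)=x_\lambda\}$. We regard $S_\lambda$ as a fixed hypersurface in $M$. By Lemma \ref{good}, its diameter is $O(\sqrt{\tau_*})$ at all times $t\ge t_*$, and it encloses $o_{t_*}$ and the minimum set of $b_{t_*}$.

For $p\in S_\lambda$, let $t_p$ be the first time after $t_*$ at which $R(p,t)=\eta\Rx(t)$. By Proposition \ref{late} and Lemma \ref{speed},
\begin{equation}\label{eq:neck}
\frac n{2R(p,t)}=T-t-\lambda\tau+O(\eps^\beta\tau)\qquad\text{for }t_*\le t\le t_p .
\end{equation}
The left side is positive, so such a time $t_p<T$ exists. At that time the left side is $o(\tau)$, by Proposition \ref{structure}(b). Therefore
\begin{equation}\label{eq:tp}
t_p=T-\lambda\tau+O(\eps^\beta\tau).
\end{equation}
On $[t_*,t_p]$ we have $0\le\p_tu\le C\sqrt R$ and $\p_t(1/R)\le-c$ at $p$. So $u(p,t)=x_\lambda+O(\sqrt{\tau_*})$, and \eqref{eq:shift} gives
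\begin{equation}\label{eq:Vu}
V(u(p,t))\sim\lambda\tau\qquad\text{for }t_*\le t\le t_p .
\end{equation}

\emph{Proof of (1).} Take $\lambda_1=\lambda_2+\delta$ and $p_i\in S_{\lambda_i}$. Write $x_i=x_{\lambda_i}$, $s_i=t_{p_i}$ and $D_i(t)=d_t(p_i,o_t)$. By \eqref{eq:shift}, $(x_2-x_1)/\sqrt{\tau_*}\to\infty$. At time $t_*$ we have $|\nabla u|=1-O(\eps)$ between the two hypersurfaces, so
\[
D_2(t_*)-D_1(t_*)=(1+O(\eps))(x_2-x_1).
\]
Since $D_i(s_i)=o(\sqrt\tau)$, Lemma \ref{speed} gives
\[
D_i(t_*)=(1+O(\eps^2))\int_{t_*}^{s_i}\sqrt{\Rx}\,dt+o(\sqrt\tau).
\]
By \eqref{eq:tp}, $s_2-s_1=\delta\tau(1+O(\eps^\beta/\delta))$. As $t\Rx(t)$ is nondecreasing, the integral over $[t_*,s_2]$ is at most $C/(\eps\delta)$ times the integral over $[s_1,s_2]$. Subtracting, we obtain
\[
\frac1{s_2-s_1}\int_{s_1}^{s_2}\sqrt{\Rx}\,dt=\big(1+O(\eps^\beta/\delta)\big)\frac{x_2-x_1}{\delta\tau}.
\]
By the mean value theorem, the last fraction equals $1/|U'(y)|$ for some $y\in[x_1,x_2]$.

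First take $\lambda_2=1+\delta$, so that $s_2<T-\tau$. The monotonicity of $t\Rx$ gives $\sqrt{\Rx(T-\tau)}\,|U'(y)|\ge1-\delta$. Next take $\lambda_1=1-\delta$, so that $s_1>T-\tau$. This gives another point $y$ with $\sqrt{\Rx(T-\tau)}\,|U'(y)|\le1+\delta$. By continuity there is a point $x$ with
\[
|U(x)/\tau-1|\le2\delta,\qquad\big|\sqrt{\Rx(T-\tau)}\,|U'(x)|-1\big|\le\delta .
\]
This holds for every $\delta$ once $\tau$ is small enough, which proves (1).

\emph{Proof of (3).} Let $t=T-\tau$. We show that the error in (3) is $O(\delta\tau)$. On $S_\lambda$ with $\delta\le\lambda\le1-\delta$, this follows from \eqref{eq:neck}--\eqref{eq:Vu}.

Let $p$ lie outside $S_\delta$. As $u$ increases in time, $V(u(p,t))\le2\delta\tau$. A segment from $p$ to the minimum set of $b_{t_*}$ crosses $S_\delta$. So Proposition \ref{structure}(a) and \eqref{eq:neck} give $n/2R(p,t_*)=\tau_*+O(\delta\tau)$. Lemma \ref{speed} then gives $n/2R(p,t)=\tau+O(\delta\tau)$.

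Let $p$ lie inside $S_{1-\delta}$. An ascending ray of $b_t$ from $p$ crosses $S_{1-\delta}$, so $n/2R(p,t)\le2\delta\tau$ by Proposition \ref{structure}(a). By convexity $u(p,t)\le\max_{S_{1-\delta}}u(\cdot,t)$, so $V(u(p,t))\ge(1-2\delta)\tau$.

It remains to bound $V(u)$ from above. Let $s=t_{p_1}<t$ for some $p_1\in S_{1+\delta}$. By Proposition \ref{structure}(c), $b_s=O(\sqrt{\tau_*})$ on $S_{1+\delta}$. An ascending ray of $b_s$ from any point inside $S_{1+\delta}$ therefore reaches this hypersurface within length $O(\sqrt{\tau_*})$. Hence
\[
u(\cdot,t)\ge u(\cdot,s)\ge x_{1+\delta}-O(\sqrt{\tau_*})\qquad\text{on }M .
\]
By \eqref{eq:shift}, $V(u(p,t))\le(1+2\delta)\tau$. This proves (3).

\emph{Proof of (2).} Let $\varrho(t)=R(o,t)/\Rx(t)$. Suppose that $\varrho\le\eta$ for all $t$ near $T$. Then Lemma \ref{speed} gives $R(o,t)\le C/(T-t)$. So $\p_tu(o,t)\le C\sqrt R$ is integrable and $u(o,t)$ is bounded. This contradicts (3). Hence $\varrho>\eta$ at times arbitrarily close to $T$.

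On the Bryant soliton $\p_tR>0$ away from the tip. By Proposition \ref{structure}(b) and (c), whenever $\eta/2\le\varrho\le1-\delta$ and $t$ is near $T$ we have
\[
(\log\varrho)'\ge c\Rx\ge \frac c{T-t}.
\]
The right side is not integrable, so $\liminf\varrho\ge1-\delta$. Thus $\varrho\to1$, and the convergence statements follow from Proposition \ref{structure}(c).
\end{proof}

\section{Blow-up rates and the standard solutions}\label{s:rates}

We return to the notation $\tau=T-t$. Theorem \ref{main}(1) can be written as
\begin{equation}\label{eq:logform}
\Rx(t)\sim\tau^{-2}\,(U/U')^2(x(t)),\qquad\log U(x(t))=\log\tau+o(1).
\end{equation}
If $V_0\sim Kx^{-m}$, then $V\sim Kx^{-m}$ by dominated convergence. Choosing $U=Kx^{-m}$ gives \eqref{eq:power}.

\begin{proof}[Proof of Theorem \ref{standard}]
Far out, $b$ is the axial coordinate up to a constant. So $\mathfrak m$ has compact support, and \eqref{eq:Vm} gives $-V'/V\sim x/2T$ and $-\log V\sim x^2/4T$. Hence $(V/V')^2\sim T/|\log V|$. Now apply \eqref{eq:logform} with $U=V$.
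\end{proof}

\begin{proof}[Proof of Theorem \ref{rates}]
The bound \eqref{eq:lower} follows from \eqref{eq:logform} and \eqref{eq:grad}. It implies that the listed conditions are necessary.

For the converse, let $U_0$ be a smooth positive convex function on a half-line that decreases to zero and has bounded second derivative. For large $s$ put
\[
\psi(s)=\sqrt{2(n-1)T}\,\Big(1-\frac n{2T}U_0(s)\Big)^{1/n}.
\]
This function is increasing and concave, and $s\psi'(s)\to0$. It therefore extends to a concave function on $[0,\infty)$ for which $ds^2+\psi^2g_{S^n}$ is a smooth metric on $\RR^N$. This metric belongs to $\cC_N$ and has singular time $T$. Its Busemann function is $s$, so $V_0=U_0$ for large $s$.

Let $\mathcal R(\tau)$ be a smooth positive function such that $\tau^2\mathcal R(\tau)$ increases to infinity as $\tau\searrow0$ and $(1/\mathcal R)'$ is bounded. Solve $U_0'=-\mathcal R(U_0)^{-1/2}$. The solution has the properties above, and $U_0'/U_0\to0$. So $V\sim U_0$ by dominated convergence. Theorem \ref{main} with $U=U_0$ gives
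\[
\Rx(t)\sim\mathcal R\big((1+o(1))\tau\big).
\]
This realizes all the listed rates with $\lambda>1$, and those with $\lambda=1$ and $\mu>0$. It also gives rates faster than any prescribed function.

For $\lambda=1$ and $-1\le\mu\le0$, let $\gamma=2/(2+\mu)\in[1,2]$ and $U_0=\exp(-kx_+^\gamma)$ with $k>0$. The function $U=G_T*U_0$ is log-concave and $U\sim V$. Laplace's method gives $-\log U\sim k'x^\gamma$, where $k'=k$ if $\gamma<2$ and $k'=k/(1+4Tk)$ if $\gamma=2$. By the convexity of $-\log U$ we may differentiate this relation, so $-U'/U\sim\gamma k'x^{\gamma-1}$. From \eqref{eq:logform},
\[
\Rx(t)\sim\gamma^{-2}(k')^{-2/\gamma}\,\tau^{-2}|\log\tau|^{\mu}.
\]
For $\gamma<2$ the constant takes every positive value as $k$ varies. For $\gamma=2$ it equals $T+1/4k$, which takes every value greater than $T$. The remaining case $\mu=-1$, $K=T$ is Theorem \ref{standard}.
\end{proof}

\end{document}
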